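\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
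\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Triple product L-functions over totally imaginary fields]
{On the critical values of twisted triple product L-functions over totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the nonvanishing hypothesis for Garrett's integral at a complex place, and the rationality of Siegel Eisenstein classes of $\Sp_6$ over totally imaginary fields. We deduce period relations for the triple product and cubic Asai L-functions of cohomological cusp forms on $\GL_2$, twisted by compatible Hecke characters. The weights are arbitrary, no self-duality is assumed, and the central point is included.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

The nonvanishing hypothesis was proved by Sun \cite{Sun} for $\GL_n\times\GL_{n-1}$. For $\GL_n(\C)\times \GL_n(\C)$ it was proved by Dong and Xue \cite{DX} at the central point, and by Jin, Liu and Sun \cite{JLS} at all balanced points. Its purpose is global: it has turned Greni\'e's work \cite{Gre} into the period relations of \cite{JLLS}, in the direction of Deligne's conjecture \cite{De2}, and has led to the $p$-adic L-functions of \cite{Liu}.

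This paper treats tensor products with three factors. Over totally real fields, their critical values have been studied by means of Shimura varieties, see \cite{Ga, GH, HK, Ch2}. Over totally imaginary fields one may try to view the triple product as a convolution for $\GL_4\times\GL_2$, and to use methods such as those of \cite{Rag, Ch3}. This requires the tensor product of two of the forms to be cohomological on $\GL_4$, which never happens for three forms of the same weight, for instance for three elliptic curves. For the Asai L-function of a cubic field extension there is no such factorization at all. Our theorem covers both situations.

Let $F$ be a totally imaginary field of degree $2d$ with ad\`ele ring $\A$, and let $E$ be an \'etale cubic algebra over $F$. Let $\Pi$ be a cohomological cuspidal automorphic representation of $\GL_2(\A_E)$, of highest weight $(\mu_1^\tau\geq\mu_2^\tau)_{\tau:E\to\C}$. Thus its component at the place defined by $\tau$ is
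\begin{equation}\label{Pi-infty}
\Ind\left(z^{\mu_1^\tau+\frac12}\,\bar z^{\mu_2^{\bar\tau}-\frac12}\otimes z^{\mu_2^\tau-\frac12}\,\bar z^{\mu_1^{\bar\tau}+\frac12}\right),
\end{equation}
and the integers $k_\tau:=\mu_1^\tau-\mu_2^\tau$ satisfy $k_\tau=k_{\bar\tau}$. Let $\chi$ be an algebraic Hecke character of $F$. Denote by $L(s,\As\Pi\otimes\chi)$ the L-function of degree $8$ given by tensor induction from $E$ to $F$. When $E=F^3$, it is $L(s,\Pi_1\times\Pi_2\times\Pi_3\otimes\chi)$.

Let $\omega$ be the restriction to $\A^\times$ of the central character of $\Pi$. Put
\[
\eta:=\chi^2\omega, \qquad\text{and write}\qquad \eta_\infty(z)=\prod_{\iota:F\to\C}\iota(z)^{\eta_\iota}.
\]
Given $\iota$, denote by $k_1,k_2,k_3$ the three integers $k_\tau$ with $\tau|_F=\iota$. Then
\begin{equation}\label{parity}
\eta_\iota\equiv\eta_{\bar\iota}\equiv k_1+k_2+k_3 \pmod 2 .
\end{equation}
We call $\Pi$ and $\chi$ \emph{compatible} if, for every $\iota$,
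\begin{equation}\label{compatible}
\eta_\iota\eta_{\bar\iota}<0\quad\text{and}\quad
k_1+k_2+k_3-2\min_j k_j\leq|\eta_\iota|-2\leq k_1+k_2+k_3 .
\end{equation}
Assume this from now on. Then $\Phi:=\{\iota\mid\eta_\iota>0\}$ is lifted from a CM type of a CM subfield of $F$, and
\[
\ell:=\frac{\eta_\iota+\eta_{\bar\iota}}{2}
\]
is an integer independent of $\iota$. The point $s=\frac12$ is critical, and it is the central point exactly when $\ell=0$. Every other critical place is reached by replacing $\chi$ with a compatible character $\chi|\cdot|^j$, see Proposition \ref{prop-critical}.

Let $\E\subset\C$ be the number field generated by $\ii=\sqrt{-1}$ and all the $\tau(E)$. Write $p(\Pi)\in\C^\times$ for the bottom degree Whittaker period of $\Pi$, and $\mathcal G(\chi)$ for the Gauss sum of $\chi$; both are recalled in Section \ref{sec-periods}. Let $S$ be a finite set of places of $F$ containing the archimedean places, those dividing $6$, and those at which $F/\Q$, $E/F$, $\Pi$ or $\chi$ ramifies. Define
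\[
\mathcal L(\Pi,\chi):=\frac{L^S(\frac12,\As\Pi\otimes\chi)}
{\pi^{d(\ell-3)}\cdot\mathcal G(\chi)\cdot p(\Pi)\cdot L^S(2,\eta)\,L^S(2,\eta^2)} .
\]

\medskip
\noindent\textbf{Theorem A.}\quad
\emph{Assume that $\Pi$ and $\chi$ are compatible, and that $\ell\geq0$.}
\begin{itemize}
\item[(i)] \emph{For every $\sigma\in\Aut(\C/\E)$, we have}
\[
\sigma\left(\mathcal L(\Pi,\chi)\right)=\mathcal L({}^\sigma\Pi,{}^\sigma\chi).
\]
\emph{In particular, $\mathcal L(\Pi,\chi)$ lies in the number field $\E\cdot\Q(\Pi,\chi)$.}
\item[(ii)] \emph{For every $\sigma\in\Aut(\C)$, the value $L^S(\frac12,\As\Pi\otimes\chi)$ vanishes if and only if $L^S(\frac12,\As{}^\sigma\Pi\otimes{}^\sigma\chi)$ does.}
\end{itemize}
\medskip

Choose an abelian variety over $\Qb$ with complex multiplication of type $(F,\Phi)$. For $\iota\in\Phi$, let $\Omega_\iota$ be a nonzero period of a holomorphic $\iota$-eigendifferential defined over $\Qb$. The subscript ``$\f$'' indicates the finite part.

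\medskip
\noindent\textbf{Corollary B.}\quad
\emph{If $\Pi$ and $\chi$ are compatible, then, for either sign of $\ell$,}
\[
L_\f(\tfrac12,\As\Pi\otimes\chi)\in\Qb\cdot p(\Pi)\cdot
\prod_{\iota\in\Phi}\Omega_\iota^{3(\eta_\iota-\eta_{\bar\iota})}\,\pi^{3\eta_{\bar\iota}+\ell+1}.
\]

The smallest weights give the following statement. In it the L-functions are normalized motivically, so that $s=3$ is the central point.

\medskip
\noindent\textbf{Corollary C.}\quad
\emph{Let $F\subset\C$ be imaginary quadratic, with CM period $\Omega$, and let $\varphi$ be a Gr\"ossencharacter of $F$ of type $(2,0)$. Let $A_1,A_2,A_3$ be modular elliptic curves over $F$ without complex multiplication. Choose finite order characters $\xi_j$ with $p_j:=L(A_j,\xi_j,1)\neq0$. Then}
\[
L(A_1\otimes A_2\otimes A_3\otimes\varphi,\,3)\in\Qb\cdot\pi^{-5}\,\Omega^{12}\,p_1p_2p_3 .
\]
\emph{If $A_j$ is defined over $\Q$, then $p_j$ may be replaced by the product of its real and imaginary periods.}
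\medskip

These results fall short of Deligne's conjecture for triple products in two respects. Firstly, \eqref{compatible} singles out one relative position of the Hodge numbers of $\chi$ and $\As\Pi$. The other positions, including that of finite order twists of a self-dual triple product, are not treated here. Secondly, $p(\Pi)$ is an automorphic period, and we compare it with the period of a motive only in the last sentence of Corollary C.

The paper is arranged as follows. Section 2 determines the critical places. In Section 3 we construct the invariant functional on the coefficient system and evaluate a positive integral attached to it. In Section 4 we show that the archimedean modular symbol is this integral times a Tate gamma factor, which proves the nonvanishing hypothesis (Proposition \ref{prop-nonvanishing}). The rationality of the Eisenstein classes (Proposition \ref{prop-Eis}) occupies Section 5. Theorem A is proved in Section 6, and the corollaries in Section 7.

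Several ideas are taken from earlier work. The general plan is that of \cite{Hi, Gre, DX, JLLS}, with Garrett's integral in place of the Rankin-Selberg integral. Deducing nonvanishing from positivity is due to Sun, although our positive integrand is not a matrix coefficient and no translation functor is used. Open orbit integrals are compared with Whittaker integrals in \cite{Ik1, LLSS}. Testing rationality on the boundary is Harder's method \cite{Ha}, and the degree estimate of Section 5 is of the kind found in \cite{Gro}.

\section{The critical places}

A point $s_0\in\frac12+\Z$ is a \emph{critical place} if the archimedean factors of $L(s,\As\Pi\otimes\chi)$ and $L(1-s,\As\Pi^\vee\otimes\chi^{-1})$ are both finite at $s_0$. In this section only, $\chi$ is not assumed to be compatible with $\Pi$.

By \eqref{Pi-infty}, the parameter of $\As\Pi\otimes\chi$ at the place defined by $\iota$ is the sum of the eight characters $z^{x_\epsilon}\bar z^{y_\epsilon}$, $\epsilon\in\{\pm1\}^3$, where
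\begin{equation}\label{xy}
x_\epsilon=\frac{\eta_\iota}{2}+\sum_{j=1}^3\epsilon_j\frac{k_j+1}{2},\qquad
y_\epsilon=\frac{\eta_{\bar\iota}}{2}-\sum_{j=1}^3\epsilon_j\frac{k_j+1}{2}.
\end{equation}
These numbers lie in $\frac12+\Z$ by \eqref{parity}.

\begin{prop}\label{prop-critical}
\emph{(i)} The point $\frac12$ is critical if and only if $x_\epsilon y_\epsilon<0$ for all $\iota$ and $\epsilon$.

\emph{(ii)} The pair $(\Pi,\chi)$ is compatible if and only if $\frac12$ is critical and every archimedean place is defined by some $\iota$ for which exactly one $x_\epsilon$ is negative.

\emph{(iii)} If $(\Pi,\chi)$ is compatible and $j\in\Z$, then $\frac12+j$ is critical if and only if $(\Pi,\chi|\cdot|^j)$ is compatible.
\end{prop}

\begin{proof}
The factors attached to $z^x\bar z^y$ are $\Gamma_\C(s+\max(x,y))$ and $\Gamma_\C(1-s-\min(x,y))$, where $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. This gives (i).

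The smallest $x_\epsilon$ is negative and the next one is positive if and only if
\[
k_1+k_2+k_3-2\min_jk_j\leq\eta_\iota-2\leq k_1+k_2+k_3 .
\]
The left hand side is nonnegative, so this forces $\eta_\iota\geq2$. In the same way, exactly one $y_\epsilon$ is positive if and only if $-\eta_{\bar\iota}-2$ satisfies these inequalities. The exceptional index is $\epsilon=(-1,-1,-1)$ in both cases, and (ii) follows.

At a critical place the sign of $x_\epsilon$ is that of $x_\epsilon-y_\epsilon$, which is not changed by twisting with $|\cdot|^j$. Thus (iii) follows from (ii).
\end{proof}

\section{Finite dimensional representations}\label{sec-finite}

Sections 3 and 4 are local, and all the groups in them are complex. ``Rational'' means defined over $\Q$.

\subsection{Notation}
For $n=1$ or $3$, let $V_n=\C^{2n}$ have the symplectic basis $e_j,e_j^*$ ($1\leq j\leq n$), with $\langle e_j,e_j^*\rangle=1$. We declare this basis rational and orthonormal, and let $K\subset\Sp(V_n)$ be the stabilizer of the norm. Put
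\[
u:=e_1\quad(n=1),\qquad u:=(e_1-e_2)\wedge(e_2-e_3)\wedge(e_1^*+e_2^*+e_3^*)\quad(n=3).
\]
Let $L$ be the Lagrangian subspace with $\wedge^nL=\C u$. Let $P$ be its stabilizer, $N$ the unipotent radical of $P$, and $\alpha(p):=\det(p|_L)$.

For $m\geq0$, let $R_m\subset(\wedge^nV_n)^{\otimes m}$ be the irreducible representation generated by $u^m:=u^{\otimes m}$. It inherits a rational structure, a norm, and an invariant bilinear form. In $\SL_2=\Sp(V_1)$ we write
\[
w=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad
a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
The group $H:=\SL_2^3$ acts on $V_3=V_1\oplus V_1\oplus V_1$, and we denote $(w,w,w)\in H$ by $w$ as well. The antilinear map $Jv:=w\bar v$ commutes with $K$, and on each $R_m$ we have
\begin{equation}\label{J-norm}
\langle Jv,v\rangle=\|v\|^2 .
\end{equation}

Put $\bG:=\Sp(V_3)\times\SL_2^3$, and embed $H$ in it diagonally. Let $\bP\subset\bG$ be the product of the four groups $P$. Note that
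\[
\dim\bG/\bP=9=\dim H .
\]
Fix integers $k_1,k_2,k_3\geq0$, and put
\[
\bR_m:=R_m\otimes R_{k_1}\otimes R_{k_2}\otimes R_{k_3},\qquad
\bu_m:=u^m\otimes u^{k_1}\otimes u^{k_2}\otimes u^{k_3}.
\]
We also need $\bu_\rho:=u^4\otimes u^2\otimes u^2\otimes u^2$.

\subsection{The invariant functional}
For $t\in\C^3$, put
\[
\gamma_t:=\left(1,(wn(t_1))^{-1},(wn(t_2))^{-1},(wn(t_3))^{-1}\right)\in\bG .
\]

\begin{lemma}\label{lemma-orbit}
The stabilizer of $L$ in $H$ is generated by the diagonally embedded torus $\{\mathrm{diag}(r,r^{-1})\}$, on which $\alpha=r$, and by
\[
U:=\{(n(z_1),n(z_2),n(z_3))\mid z_1+z_2+z_3=0\}.
\]
If $t_1+t_2+t_3\neq0$, then $\gamma_t\bP\in\bG/\bP$ has stabilizer $\{\pm1\}$ in $H$, and its orbit is open.
\end{lemma}

\begin{proof}
The sum of the $i$-th and $j$-th planes of $V_3$ meets $L$ in $\C(e_i-e_j)$. Hence an element of $H$ preserving $L$ multiplies $e_1,e_2,e_3$ by one scalar $r$, and the first assertion follows. The group $U$ translates $t$ by the vectors with sum zero, and the torus multiplies $t$ by $r^2$. This gives the second assertion.
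\end{proof}

We call $m$ \emph{admissible} if $m\equiv k_1+k_2+k_3 \pmod 2$ and
\[
k_1+k_2+k_3-2\min_jk_j\leq m\leq k_1+k_2+k_3 .
\]

\begin{lemma}\label{lemma-lambda}
If $m$ is admissible, then the space of $H$-invariant functionals on $\bR_m$ has dimension one. It has a rational generator $\lambda_m$, and $\lambda_m(\gamma\bu_m)\neq0$ whenever $\gamma\bP$ lies in the open orbit.
\end{lemma}

\begin{proof}
By the Borel-Weil theorem, $\lambda\mapsto(g\mapsto\lambda(g\bu_m))$ identifies these functionals with the left $H$-invariant regular functions on $\bG$ which transform under $\bP$ with weight $(m;k_1,k_2,k_3)$. Thus Lemma \ref{lemma-orbit} gives everything except existence.

The representation $R_1$ of $\Sp(V_3)$ is the primitive part of $\wedge^3V_3$. Its restriction to $H$ is the sum of $V_1\otimes V_1\otimes V_1$ and the three standard representations. So there are nonzero rational invariant functions $D_0,D_1,D_2,D_3$ of weights $(1;1,1,1)$, $(1;1,0,0)$, $(1;0,1,0)$, $(1;0,0,1)$. Put $p=(k_1+k_2+k_3-m)/2$. Admissibility says that $p$ is an integer with $0\leq p\leq\min_jk_j$. The function $D_0^p\prod_jD_j^{k_j-p}$ has the required weight.
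\end{proof}

\subsection{A positive integral}
Let $\varpi$ be a rational generator of the line $\wedge^9(\mathrm{Lie}\,\bG/\mathrm{Lie}\,\bP)^*$, and let $\varpi_g$ be its translate by $g\in\bG$ to the point $g\bP$. The group $\bP$ acts on $\varpi$ and on $\bu_\rho$ by the same character. Fix a rational generator $\mathbf h$ of $\wedge^9\mathrm{Lie}\,H$, and put
\[
\Delta(g):=\varpi\left(\Ad(g^{-1})\mathbf h\right).
\]
This is a rational, left $H$-invariant regular function on $\bG$. It is nonzero exactly when $g\bP$ lies in the open orbit.

Let $X_H:=H/\SU(2)^3$. In the coordinates $h_j=n(z_j)a(y_j)$ it has the invariant volume form $dx:=\prod_jy_j^{-3}\,dz_j\,dy_j$, where $dz_j$ is the Lebesgue measure on $\C$.

\begin{lemma}\label{lemma-positive}
Let $m$ be admissible, and let $\gamma\in\bG(\Q)$ be such that $\gamma\bP$ lies in the open orbit. Writing $x=h\,\SU(2)^3$, we have
\[
\int_{X_H}\frac{dx}{\|h^{-1}\gamma\bu_m\|^2\,\|h^{-1}\gamma\bu_\rho\|^2}\in\pi^3\,\Q_{>0}.
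\]
\end{lemma}

\begin{proof}
The density $\nu:=|\varpi_g|^2/\|g\bu_\rho\|^2$ on $\bG/\bP$ is well defined, and it is invariant under the maximal compact subgroup of $\bG$. So is the ninth power of the K\"ahler form $\ii\,\partial\bar\partial\log\|g\bu_\rho\|^2$, whose class is $2\pi$ times an integral class. At the base point the two differ by a rational factor. Hence $\nu(\bG/\bP)\in\pi^9\Q_{>0}$. By Schur orthogonality,
\[
\int_{\bG/\bP}\frac{|\lambda_m(g\bu_m)|^2}{\|g\bu_m\|^2}\,d\nu
=\frac{\|\lambda_m\|^2}{\dim\bR_m}\,\nu(\bG/\bP)\in\pi^9\,\Q_{>0}.
\]
Pull back the left hand side by $h\mapsto h\gamma\bP$, which is a double covering of the open orbit. It becomes
\[
\frac12\,|\lambda_m(\gamma\bu_m)\Delta(\gamma)|^2\int_H\frac{dh}{\|h\gamma\bu_m\|^2\,\|h\gamma\bu_\rho\|^2},
\]
where $dh$ is the Haar measure defined by the holomorphic form dual to $\mathbf h$. The factor in front is a positive rational number. Since the unit $3$-sphere has volume $2\pi^2$, the image of $dh$ on $X_H$ lies in $\pi^6\Q_{>0}\cdot dx$. Replacing $h$ by $h^{-1}$ finishes the proof.
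\end{proof}

\section{Infinite dimensional representations}\label{sec-infinite}

\subsection{The cohomological vectors}
Let $n=1$ or $3$, and put $X:=\Sp(V_n)/K$, with base point $o$. The group $\Sp(V_n)$ acts on the differential forms on $X$ with values in $R_m\otimes\overline{R_{m'}}$, and we write this action as $g_*$. To such a form $\beta$ we attach the vector valued function $\tilde\beta(g):=(g^{-1}_*\beta)_o$. This is the usual identification of forms with relative Lie algebra cochains.

For $x=go$, put $J_x:=gJg^{-1}$. By \eqref{J-norm}, the Lagrangian $J_xL$ is transversal to $L$. Hence $J_xL=\exp(Z)JL$ for a unique $Z=Z(x)\in\mathrm{Lie}\,N$. Let $dZ$ be a nonzero rational translation invariant holomorphic form of top degree on $\mathrm{Lie}\,N$. Define $\kappa=\kappa^{m,m'}$ to be the pull-back to $X$ of
\[
dZ\otimes\exp(Z)Ju^m\otimes\overline{u^{m'}} .
\]
It is closed, since it comes from a holomorphic form of top degree. It has degree $6$ for $n=3$, and degree $1$ for $n=1$. The map $x\mapsto J_xL$ is $P$-equivariant, so
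\begin{equation}\label{kappa-P}
p^{-1}_*\kappa=\alpha(p)^{m+n+1}\,\overline{\alpha(p)}^{\,-m'}\,\kappa\qquad(p\in P).
\end{equation}
Thus the coordinates of $\tilde\kappa$ are $K$-finite vectors in the representation obtained by normalized induction from $\alpha^{m+\frac{n+1}2}\bar\alpha^{-m'-\frac{n+1}2}$.

Take $n=1$ and $m=m'=k$. The induced representation is then irreducible and tempered, and it is the restriction of \eqref{Pi-infty} to $\SL_2$ when $k=k_\tau$. Put $\psi(t):=e^{2\pi\ii(t+\bar t)}$. For a $K$-finite vector $f$ and $\xi\in\C^\times$, consider the Jacquet integral
\[
W_f^\xi(g):=\int_\C f(wn(t)g)\,\psi(-\xi t)\,dt ,
\]
defined by analytic continuation in the inducing character. The function $t\mapsto f(wn(t)g)$ is $O((1+|t|)^{-2})$, and it varies continuously in $L^2(\C)$ with that character. Hence $\xi\mapsto W_f^\xi(g)$ is also its Fourier transform in the $L^2$ sense. Applying $f\mapsto W_f^1$ to the coordinates of $\tilde\kappa^{k,k}$, we obtain a nonzero closed $1$-form $\vartheta_k$. It generates the first cohomology of the Whittaker model.

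From now on $m$ and $m'$ are admissible, $\kappa$ denotes the restriction to $X_H$ of the $6$-form $\kappa^{m,m'}$, and $\lambda:=\lambda_m\otimes\overline{\lambda_{m'}}$. Give $U$ the measure $dz_2\,dz_3$. The \emph{archimedean modular symbol} is
\begin{equation}\label{Z-infty}
\mathcal Z:=\int_{U\backslash X_H}\lambda\left(\kappa\wedge\vartheta_{k_1}\wedge\vartheta_{k_2}\wedge\vartheta_{k_3}\right),
\end{equation}
where $\vartheta_{k_j}$ lives on the $j$-th factor of $X_H$. It is Garrett's local integral evaluated on the cohomological vectors. The following is the nonvanishing hypothesis for this integral, together with the exact power of $\pi$.

\begin{prop}\label{prop-nonvanishing}
Assume that $\ell:=(m-m')/2\geq0$. Then \eqref{Z-infty} converges absolutely, and
\[
\mathcal Z\in\pi^{3-\ell}\,\Q(\ii)^\times .
\]
\end{prop}

\subsection{The integral over the open orbit}
For $t\in\C^3$, define a function $A(t,x)$ on $X_H$ by
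\[
A(t,x)\,dx=\lambda\Big(\kappa\wedge\bigwedge_{j=1}^3(wn(t_j))^{-1}_*\kappa^{k_j,k_j}\Big).
\]
Put
\[
p:=\frac{k_1+k_2+k_3-m}{2},\qquad q:=\frac{k_1+k_2+k_3-m'}{2}=p+\ell .
\]

\begin{lemma}\label{lemma-open}
Suppose that $T:=t_1+t_2+t_3\neq0$. Then $A(t,\cdot)$ is integrable and has constant argument. Moreover,
\[
\int_{X_H}A(t,x)\,dx=c\cdot T^{-1-p}\,\bar T^{\,q}
\]
for a constant $c\in\pi^3\,\Q(\ii)^\times$.
\end{lemma}

\begin{proof}
Put $\gamma=\gamma_t$. On the cell of $\bG/\bP$ opposite to $\gamma\bP$, consider the holomorphic $\bR_m$-valued $9$-form whose value at $g\bP$ is
\begin{equation}\label{holo-form}
\frac{\varpi_g\otimes g\bu_m}{\langle g\bu_\rho,\gamma\bu_\rho\rangle\,\langle g\bu_m,\gamma\bu_m\rangle}.
\end{equation}
If $\gamma$ is replaced by $1$, then taking $g=\exp(Z)w$ shows that \eqref{holo-form} is a nonzero rational multiple of $dZ\otimes\exp(Z)J\bu_m$. Translate this identity by $\gamma$. It follows that, up to a constant in $\Q^\times$, the form $A(t,x)\,dx$ is obtained by pulling back \eqref{holo-form} along
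\[
\Psi:X_H\to\bG/\bP,\qquad x\mapsto J_x(\gamma\bP),
\]
tensoring with $\overline{\gamma\bu_{m'}}$, and applying $\lambda$.

We compute at $x=o$. We have $\Psi(o)=g\bP$ with $g=w\bar\gamma$. By \eqref{J-norm}, the denominator of \eqref{holo-form} is then $\|\gamma\bu_\rho\|^2\|\gamma\bu_m\|^2$. If $Y\in\mathrm{Lie}\,H$ is Hermitian, then $J_{\exp(Y)o}=\exp(2Y)J$, so that $\Psi(\exp(Y)o)=\exp(2Y)g\bP$. The Pauli matrices form both a real basis of the Hermitian elements and a $\Q(\ii)$-basis of $\mathfrak{sl}_2(\Q(\ii))$. Therefore $\Psi^*\varpi_g$ is a fixed element of $\Q(\ii)^\times$ times $\Delta(g)\,dx$. Since $w\in H$, and $\lambda_m$ and $\Delta$ are rational and $H$-invariant,
\[
\lambda_m(g\bu_m)=\overline{\lambda_m(\gamma\bu_m)},\qquad\Delta(g)=\overline{\Delta(\gamma)} .
\]
Passing from $o$ to $ho$ amounts to replacing $\gamma$ by $h^{-1}\gamma$. We conclude that
\[
A(t,ho)=c_0\cdot\frac{\overline{\lambda_m(\gamma\bu_m)\,\lambda_{m'}(\gamma\bu_{m'})\,\Delta(\gamma)}}
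{\|h^{-1}\gamma\bu_m\|^2\,\|h^{-1}\gamma\bu_\rho\|^2},\qquad c_0\in\Q(\ii)^\times .
\]
So the argument is constant. For $t=(1,0,0)$, Lemmas \ref{lemma-lambda} and \ref{lemma-positive} show that the integral converges to some $c\in\pi^3\Q(\ii)^\times$.

Translation by $U$ shows that the integral depends only on $T$; call it $M(T)$. For $b=\mathrm{diag}(r,r^{-1})$ we have $wn(t_j)b^{-1}=b\,wn(r^2t_j)$. Thus translation by $b$ and \eqref{kappa-P} give
\[
M(T)=r^{-m-4}\,\bar r^{m'}\prod_{j=1}^3r^{k_j+2}\,\bar r^{-k_j}\cdot M(r^2T)=r^{2p+2}\,\bar r^{-2q}\,M(r^2T).
\]
This proves the lemma.
\end{proof}

\subsection{Passage to the Whittaker model}
\begin{lemma}\label{lemma-Tate}
Let $q\geq p\geq0$ be integers. On $\C^\times$, the Fourier transform of the locally integrable function $T^{-1-p}\bar T^q$, with kernel $\psi(-\xi T)$, is
\[
\frac{(-1)^p\,q!}{2\ii\,p!}\,(2\pi\ii)^{p-q}\,\xi^p\,\bar\xi^{-1-q}.
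\]
\end{lemma}

\begin{proof}
Since $\partial_{\bar T}T^{-1}=\pi\delta_0$, the transform of $T^{-1}$ on $\C^\times$ is $(2\ii\bar\xi)^{-1}$. The distributions $T^{-1-p}\bar T^q$ and $\frac{(-1)^p}{p!}\bar T^q\partial_T^pT^{-1}$ agree away from $0$ and are homogeneous of degree greater than $-2$, so they are equal. Now $\partial_T$ transforms to multiplication by $2\pi\ii\xi$, and multiplication by $\bar T$ transforms to $-(2\pi\ii)^{-1}\partial_{\bar\xi}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-nonvanishing}]
Since $\lambda$ is invariant, there is a finite sum
\[
A(t,ho)=\sum_if_i(h)\prod_{j=1}^3f_{ij}(wn(t_j)h_j),
\]
where $f_i$ and $f_{ij}$ are linear combinations of the coordinates of $\tilde\kappa^{m,m'}$ and $\tilde\kappa^{k_j,k_j}$, respectively. For $h=(n(z_j)a(y_j))_j$, the value $f_i(h)$ depends only on $y=(y_1,y_2,y_3)$ and $z=z_1+z_2+z_3$; call it $F_i(z,y)$. Then $\mathcal Z=\mathcal Z(1)$, where
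\begin{equation}\label{Z-xi}
\mathcal Z(\xi):=\sum_i\int_{y_j>0}\Big(\int_\C F_i(z,y)\psi(\xi z)\,dz\Big)\prod_{j=1}^3W^\xi_{f_{ij}}(a(y_j))\,\frac{dy_j}{y_j^3}.
\end{equation}

We check convergence. By \eqref{kappa-P}, we have $|f_i(h)|\ll\|h^{-1}u\|^{-2\ell-4}$. Direct calculation gives
\[
\|h^{-1}u\|^2=\frac{(y_1+y_2+y_3)^2+|z|^2}{y_1y_2y_3}.
\]
Hence
\[
\int_\C|F_i(z,y)|\,dz\ll(y_1y_2y_3)^{\ell+2}\,(y_1+y_2+y_3)^{-2\ell-2}.
\]
By temperedness, $W^\xi_{f_{ij}}(a(y_j))$ is $O(y_j^{1-\varepsilon})$ for every small $\varepsilon>0$, and it decays rapidly at infinity. Both estimates are locally uniform in $\xi\in\C^\times$. The function $(y_1y_2y_3)^{\ell-\varepsilon}(y_1+y_2+y_3)^{-2\ell-2}$ is integrable on bounded sets, as $\ell+1-3\varepsilon>0$. So \eqref{Z-xi} converges absolutely, and it is continuous on $\C^\times$. The estimates also allow $\ell$ to vary a little. Thus the local integral, formed with flat sections, is holomorphic at the point considered.

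Take $\phi\in C_c^\infty(\C^\times)$, and put $\hat\phi(T)=\int\phi(\xi)\psi(-\xi T)\,d\xi$. By Lemma \ref{lemma-open}, the integral of $|A((T,0,0),x)|$ over $X_H$ is $|c|\,|T|^{\ell-1}$. Therefore
\[
\int_\C\int_{X_H}\hat\phi(T)\,A((T,0,0),x)\,dx\,dT
\]
converges absolutely, and we may integrate over $y$ last.

Fix $y$ and $i$. The integral over $z_1,z_2,z_3$, as a function of $T$, is the convolution of $z\mapsto F_i(-z,y)$ with the three functions $t\mapsto f_{ij}(wn(t)a(y_j))$. The first function lies in $L^1$, and the others lie in $L^{6/5}$. By the inequalities of Young and Hausdorff-Young, the convolution lies in $L^2$, and its Fourier transform is the product of the four transforms. This product is the integrand of \eqref{Z-xi}. We obtain
\[
c\int_\C\hat\phi(T)\,T^{-1-p}\,\bar T^q\,dT=\int_\C\phi(\xi)\,\mathcal Z(\xi)\,d\xi .
\]
Since $\phi$ is arbitrary, Lemma \ref{lemma-Tate} gives
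\[
\mathcal Z=c\cdot\frac{(-1)^p\,q!}{2\ii\,p!}\,(2\pi\ii)^{-\ell}\in\pi^{3-\ell}\,\Q(\ii)^\times . \qedhere
\]
\end{proof}

The same argument relates our normalization of $\vartheta_k$ to Hecke's integral.

\begin{lemma}\label{lemma-torus}
For $0\leq p\leq k$, let $\vartheta_{k,p}$ be the coefficient of $e_1^{k-p}(e_1^*)^p\otimes\overline{e_1^p(e_1^*)^{k-p}}$ in $\vartheta_k$. Then the integral of $\vartheta_{k,p}$ over the geodesic $\{a(y)o\mid y>0\}$ lies in $\Q(\ii)^\times$.
\end{lemma}

\begin{proof}
Put $\zeta=y^2/\bar t$. Up to a factor in $\Q^\times$, the restriction of $(wn(t))^{-1}_*\kappa^{k,k}$ to the geodesic is
\[
\frac{d\zeta}{(\zeta+t)^{k+2}}\otimes(\zeta e_1+e_1^*)^k\otimes\overline{(e_1^*-te_1)^k}.
\]
Here $\zeta/t$ runs over the positive real numbers. So the coefficient in question has constant argument, and its integral is a nonzero rational multiple of $t^{-1-p}\bar t^{\,p}$. Since the chosen monomial is fixed by $a(y)$, the integral of $\vartheta_{k,p}$ has the form $\int_0^\infty W^1_f(a(y))\,dy/y$, which converges absolutely. Pair with $\hat\phi$ as above, and apply Lemma \ref{lemma-Tate} with $q=p$.
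\end{proof}

\section{The Eisenstein cohomology spaces}\label{sec-Eis}

\subsection{The Eisenstein classes}
We return to the global setting, and assume that $\ell\geq0$. Equip $V:=E^2$ with the symplectic form $\tr_{E/F}(x_1y_2-x_2y_1)$. Let $G:=\Sp(V)\cong\Sp_6$, and let $P\supset N$ and $\alpha$ be attached as before to the Lagrangian
\[
L:=\{(x_1,x_2)\mid\tr_{E/F}x_1=0,\ x_2\in F\}.
\]
Identify each archimedean completion of $F$ with $\C$ through the element $\iota\in\Phi$ which defines it, and order the three embeddings of $E$ above $\iota$. Then $(V,L)\otimes_\iota\C$ is the pair of Section 3. Put $m_\iota:=|\eta_\iota|-2$ for every $\iota$. By \eqref{parity} and \eqref{compatible}, both $m_\iota$ and $m_{\bar\iota}$ are admissible, and $(m_\iota-m_{\bar\iota})/2=\ell$ for $\iota\in\Phi$. Define
\[
R_\eta:=\bigotimes_{\iota\in\Phi}R_{m_\iota}\otimes\overline{R_{m_{\bar\iota}}},\qquad
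\kappa_\infty:=\bigwedge_{\iota\in\Phi}\kappa^{m_\iota,m_{\bar\iota}} .
\]
The representation $R_\eta$ of $G(F)$ is defined over $\E$. Write $\rmH^q(G,R_\eta)$ for the cohomology of $G(F)\backslash G(\A)/K_\infty K_\f$ with coefficients in $R_\eta$, in the limit over the compact open subgroups $K_\f$. Every $\sigma\in\Aut(\C)$ induces a $\sigma$-linear $G(\A_\f)$-equivariant map from it to $\rmH^q(G,R_{{}^\sigma\eta})$.

Let $I(\eta)$ be the space of smooth functions on $G(\A)$ such that
\[
f(pg)=\eta(\alpha(p))\,|\alpha(p)|^2f(g),\qquad p\in P(\A).
\]
By \eqref{kappa-P}, the coordinates of $\tilde\kappa_\infty$ lie in its archimedean part. The character $\eta^2$ is not a power of $|\cdot|$. By \cite[Proposition 1.6]{Ik2}, the Eisenstein series of a flat section of $I(\eta|\cdot|^s)$ therefore becomes entire after multiplication by $L^{S'}(s+2,\eta)L^{S'}(2s+2,\eta^2)$, for a large finite set $S'$. These Euler products converge at $s=0$, so the series is holomorphic there. For $f\in I(\eta)_\f$, the Eisenstein series of $\tilde\kappa_\infty\otimes f$ is thus a closed form. Denote it, and its class, by
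\[
\Eis(f)\in\rmH^{6d}(G,R_\eta).
\]
Put ${}^\sigma f:=\sigma\circ f\in I({}^\sigma\eta)_\f$. Since $({}^\sigma\eta)_\iota=\eta_{\sigma^{-1}\iota}$ and $({}^\sigma\eta)_\iota+({}^\sigma\eta)_{\bar\iota}=2\ell$, the pair $({}^\sigma\Pi,{}^\sigma\chi)$ is again compatible, with the same $\ell$. Our aim in this section is the following result.

\begin{prop}\label{prop-Eis}
For $\sigma\in\Aut(\C)$, we have $\sigma(\Eis(f))=\pm\Eis({}^\sigma f)$. The sign is independent of $f$, and it is $+$ if $\sigma$ fixes $\E$.
\end{prop}

\subsection{The discrete spectrum}
At almost all places, the Satake parameter of $I(\eta)$ in $\GL_7(\C)$ is given by the seven characters
\begin{equation}\label{seven}
1,\qquad\left(\eta|\cdot|^j\right)^{\pm1}\quad(j=-1,0,1).
\end{equation}
Write $\eta=\eta_0|\cdot|^\ell$. The unitary character $\eta_0$ has infinite order.

\begin{lemma}\label{lemma-discrete}
No representation in the discrete spectrum of $G(\A)$ has the Satake parameters \eqref{seven} at almost all places.
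\end{lemma}

\begin{proof}
Suppose that $\Sigma$ is such a representation. Fix a place $v$ at which its parameter is \eqref{seven} and $\eta_{0,v}^2\neq1$. The parameter of a unitary representation is stable under $\theta\mapsto\bar\theta^{-1}$. If $\ell>0$, this fails for $\theta=\eta_{0,v}|\cdot|_v^{\ell+1}$. Hence $\ell=0$.

We use the following consequence of the doubling method \cite[\S9]{Ya}: the partial standard L-function of a cuspidal representation of $\Sp_{2r}(\A)$, twisted by a Hecke character whose square is not a power of $|\cdot|$, is entire. Let $\Sigma_0$ be the component on $\Sp_{2r}$ of the cuspidal support of $\Sigma$.

If $r=3$, then by \eqref{seven} the twist of the partial L-function of $\Sigma$ by $\eta^{-1}$ has a pole at $s=2$. This is impossible.

If $r=2$, then the character of $\GL_1$ in the cuspidal support is not unitary, by Langlands' square integrability criterion \cite[I.4.11]{MW}. So the parameter of $\Sigma_{0,v}$ contains exactly two non-unitary characters $\theta^{\pm1}$, where $\theta=\eta_v^{\pm1}|\cdot|_v$. Since $\bar\theta\neq\theta$, this contradicts the unitarity of $\Sigma_0$.

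If $r=1$, then the local components of $\Sigma_0$ are unitary and generic, so their parameters do not contain $\eta^{\pm1}|\cdot|$. They are therefore $\eta,1,\eta^{-1}$ almost everywhere. The twist by $\eta^{-1}$ has a pole at $s=1$, which is impossible.

Thus $r=0$. By \cite[Theorem 4.4]{JS}, the representation $\Sigma$ is supported on the Borel subgroup, and its exponents are Weyl conjugates of $(\eta|\cdot|,\eta,\eta|\cdot|^{-1})$. Write an exponent as $\theta=(\eta^{\epsilon_i}|\cdot|^{x_i})_{1\leq i\leq3}$, with $\epsilon_i=\pm1$. By the square integrability criterion,
\begin{equation}\label{L2}
(x_1,x_2,x_3)=(-1,-1,0)\quad\text{or}\quad(-1,0,-1).
\end{equation}
Let $\beta$ be a simple root such that $\theta\circ\beta^\vee=\eta^a|\cdot|^x$ with $a\neq0$ and $x\leq0$. We claim that $s_\beta\theta$ is also an exponent of $\Sigma$. Indeed, on the Levi subgroup of semisimple rank one attached to $\beta$, the Eisenstein series are holomorphic at the dominant character $s_\beta\theta$. Their derivatives there span all the automorphic forms with this cuspidal support \cite[Theorem 14]{Fr}. Such a form is determined by the $s_\beta\theta$-part of its constant term, and the claim follows.

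In the second case of \eqref{L2}, the long simple root produces an exponent with real part $(-1,0,1)$, contrary to \eqref{L2}. In the first case, the long simple root changes $\epsilon_3$, so we may assume that $\epsilon_2\neq\epsilon_3$. Then the last two coordinates can be exchanged, which leads to the second case. This contradiction finishes the proof.
\end{proof}

\subsection{Multiplicity one}
Fix $K_\f$. Let $\mathfrak m$ be the system of Hecke eigenvalues defined by \eqref{seven}, outside a large finite set of places. The subscript $\mathfrak m$ denotes the generalized eigenspace.

\begin{lemma}\label{lemma-mult}
We have $\dim\rmH^{6d}(G,R_\eta)^{K_\f}_{\mathfrak m}\leq\dim I(\eta)_\f^{K_\f}$.
\end{lemma}

\begin{proof}
We use two theorems of Franke \cite[Theorems 18 and 14]{Fr}. By the first, $\rmH^\bullet(G,R_\eta)$ is the relative Lie algebra cohomology, with coefficients in $R_\eta$, of the space of automorphic forms having the generalized infinitesimal character of $R_\eta^\vee$. By the second, this space has a finite filtration whose graded pieces are sums of direct summands of the modules
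\begin{equation}\label{piece}
\Ind_{Q(\A)}^{G(\A)}\left(\Sigma\otimes\Sym(\mathfrak a_Q)\right).
\end{equation}
Here $Q$ is a standard parabolic subgroup with Levi factor $M$, and $\Sigma$ is a representation in the discrete spectrum of $M$, twisted by a real exponent $\nu$ in the closed positive chamber. Each conjugacy class of pairs $(M,\Sigma)$ is counted with the multiplicity of $\Sigma$ in the discrete spectrum.

We first bound the degrees in which \eqref{piece} has cohomology. By \cite[III.3.3]{BW}, a complex place contributes a shift of degree by $l(w_1)+l(w_2)$, where $w_1,w_2$ are Kostant representatives. They move the two components of the infinitesimal character of $R_\eta$ to regular $M$-dominant weights $\Lambda_1,\Lambda_2$, and $(-\Lambda_1,-\Lambda_2)$ must be the infinitesimal character of $\Sigma$ at this place. The length $l(w_i)$ is the number of roots $\beta$ of the unipotent radical $N_Q$ with $\langle\Lambda_i,\beta^\vee\rangle<0$. Since $\Sigma$ is unitary up to the twist by $\nu$, we have
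\[
\Lambda_2=-w_M\Lambda_1-2\nu,
\]
where $w_M$ is the longest Weyl element of $M$. Hence $\langle\Lambda_1,\beta^\vee\rangle>0$ implies $\langle\Lambda_2,w_M\beta^\vee\rangle<0$. Therefore $l(w_1)+l(w_2)\geq\dim N_Q$, and the total shift is at least $d\dim N_Q$.

Now $\dim N_Q\geq7$, unless $Q=G$, or $M=\GL_1\times\Sp_4$, or $M=\GL_3$. It remains to examine these three cases when \eqref{piece} has the eigenvalues $\mathfrak m$. The first is excluded by Lemma \ref{lemma-discrete}.

In the second case $\dim N_Q=5$. The component of $\Sigma$ on $\Sp_4$ is not trivial, because $|\cdot|_v$ does not occur in \eqref{seven} when $\eta_{0,v}\neq1$. By strong approximation, it is nontrivial at every archimedean place. A nontrivial irreducible unitary representation of $\Sp_4(\C)$ has no cohomology below the real rank $2$, see \cite[V.3]{BW}. So there is no cohomology below degree $5d+2d>6d$.

In the third case $\dim N_Q=6$, and $\Sigma$ is either cuspidal or a character \cite{MW0}. By \cite[Theorem 4.4]{JS}, it equals $\eta^{\pm1}\circ\det$. These two choices are conjugate, and they have multiplicity one. So only one module \eqref{piece} occurs. The Kostant representatives are determined by the infinitesimal character of $\Sigma$, and their total length is $6d$. The cohomology in degree $6d$ thus comes from the zeroth cohomology of $M$. Only the constants in $\Sym(\mathfrak a_Q)$ contribute, and we get at most one copy of $I(\eta)_\f$.
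\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Eis}]
Let $\mathfrak n$ be the complexified Lie algebra of $N(F_\infty)$. The $N(F_\infty)$-invariant forms on the symmetric space compute $\rmH^\bullet(\mathfrak n,R_\eta)$, which is a tensor product over the embeddings $\iota$. The class $[\kappa_\infty]$ is the tensor product of rational generators of the lines $\rmH^6(\mathfrak n_\iota,R_{m_\iota})$ and $\rmH^0(\mathfrak n_{\bar\iota},R_{m_{\bar\iota}})$, for $\iota\in\Phi$. In particular, it spans a K\"unneth summand of $\rmH^{6d}(\mathfrak n,R_\eta)$.

Let $c\in\rmH^{6d}(G,R_\eta)^{K_\f}$ and $g\in G(\A_\f)$. Restrict $c$ to the lattice $\Gamma_N=N(F)\cap gK_\f g^{-1}$, and let $r(c)(g)$ be the coefficient of $[\kappa_\infty]$ in
\[
\rmH^{6d}(\Gamma_N,R_\eta)\cong\rmH^{6d}(\mathfrak n,R_\eta).
\]
This isomorphism commutes with $\Aut(\C)$, since it is given by integrating polynomial forms over simplices with rational vertices in the vector space $N(F_\infty)$. An automorphism $\sigma$ permutes the factors of $[\kappa_\infty]$, and may reorder the embeddings of $E$ above each $\iota$. Therefore
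\begin{equation}\label{r-sigma}
r(\sigma c)=\pm\,\sigma\circ r(c),
\end{equation}
with a sign which is independent of $c$ and is $+$ if $\sigma$ fixes $\E$.

We claim that $r(\Eis(f))=f$. The left hand side is computed from the constant term along $P$. By the Bruhat decomposition, this constant term is a sum of four terms, indexed by $0\leq j\leq3$, and the term $j=0$ is $\tilde\kappa_\infty\otimes f$. Consider the unit circle in the center of the Levi factor $\GL_3$ at one archimedean place. It acts on the $j$-th term through $\eta^{3-2j}$, and these four characters are distinct since $\eta_\iota\neq\eta_{\bar\iota}$. Hence each term is closed, and only the term $j=0$ has a component along $[\kappa_\infty]$. This proves the claim.

By the claim and Lemma \ref{lemma-mult}, the map
\[
\Eis:I(\eta)_\f^{K_\f}\longrightarrow\rmH^{6d}(G,R_\eta)^{K_\f}_{\mathfrak m}
\]
is bijective, with inverse $r$. The same holds for ${}^\sigma\eta$. Now $\sigma(\Eis(f))$ has the Hecke eigenvalues of $I({}^\sigma\eta)$, and its image under $r$ is $\pm{}^\sigma f$ by \eqref{r-sigma}. So it equals $\pm\Eis({}^\sigma f)$.
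\end{proof}

\section{Proof of Theorem A}

\subsection{Periods}\label{sec-periods}
Let $\psi$ be the character of $F\backslash\A$ whose archimedean components are those of Section 4. We form Whittaker models with respect to $\psi\circ\tr_{E/F}$. For $\sigma\in\Aut(\C)$, define $t_\sigma\in\widehat\Z^\times$ by $\sigma(\psi(x))=\psi(t_\sigma x)$ for $x\in\A_\f$. The Gauss sum of $\chi$ is the usual product of the local sums of $\chi_v^{-1}$ against $\psi_v$. It is a nonzero algebraic number, and
\begin{equation}\label{Gauss}
\sigma(\mathcal G(\chi))={}^\sigma\chi(t_\sigma)\,\mathcal G({}^\sigma\chi).
\end{equation}
For $W$ in the Whittaker model of $\Pi_\f$, put
\[
{}^\sigma W(g):=\sigma\left(W(\mathrm{diag}(t_\sigma^{-1},1)\,g)\right).
\]
This lies in the Whittaker model of ${}^\sigma\Pi_\f$, and ${}^\sigma\Pi$ is cohomological and cuspidal \cite{Ha, Clo}.

Let $\vartheta_\infty$ be the product of the forms $\vartheta_{k_\tau}$, for the $3d$ embeddings $\tau$ above $\Phi$ in a fixed order. Let $\phi_W$ be the cuspidal $3d$-form with Whittaker function $\tilde\vartheta_\infty\otimes W$. Being rapidly decreasing, it defines a compactly supported class $[\phi_W]$, see \cite[\S5]{Bo}. The representation $\Pi_\f$ occurs exactly once in this degree, and it does not occur in the boundary cohomology. By Schur's lemma, $\sigma[\phi_W]$ is a nonzero multiple of $[\phi_{{}^\sigma W}]$, with a factor independent of $W$. The Whittaker periods of \cite{Hi, RS} are nonzero numbers $p({}^\sigma\Pi)$, chosen so that
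\begin{equation}\label{period}
\sigma\left(\frac{[\phi_W]}{p(\Pi)}\right)=\frac{[\phi_{{}^\sigma W}]}{p({}^\sigma\Pi)}\qquad\text{for all }\sigma\in\Aut(\C/\E).
\end{equation}
They depend on $\chi$ only through $\Phi$.

\subsection{Garrett's integral}
Let $\tilde G:=\GSp(V)$, with similitude character $\nu$, and let $\tilde P$ be the stabilizer of $L$. Let
\[
\tilde H:=\{h\in\GL_2(E)\mid\det h\in F^\times\}\subset\tilde G,
\]
viewed as a group over $F$. Let $Z$ be the center of $\tilde G$, and put $U:=\{n(z)\mid\tr_{E/F}z=0\}$. Denote by $\tilde I(\chi)$ the space of smooth functions on $\tilde G(\A)$ which transform on the left under $\tilde P(\A)$ by
\begin{equation}\label{similitude}
\omega(\alpha\nu^{-2})\cdot\chi(\alpha^2\nu^{-3})\cdot|\alpha^2\nu^{-3}| .
\end{equation}
Restriction to $G(\A)$ maps $\tilde I(\chi)$ to $I(\eta)$, and commutes with forming Eisenstein series.

We recall the integral of Garrett \cite{Ga} and Piatetski-Shapiro and Rallis \cite{PSR}; see also \cite[\S4]{Ch1}. The twist by $\chi$ is included by extending $\chi$ to a Hecke character of $E$. Let $f_s$ be a flat section of $\tilde I(\chi|\cdot|^s)$, with Eisenstein series $\mathcal E(f_s)$. Let $\phi\in\Pi$ have Whittaker function $W_\phi$. For $\mathrm{Re}\,s$ large,
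\begin{equation}\label{unfold}
\int_{Z(\A)\tilde H(F)\backslash\tilde H(\A)}\mathcal E(f_s)\,\phi
=\mathrm{vol}(U(F)\backslash U(\A))\int_{Z(\A)U(\A)\backslash\tilde H(\A)}f_s\,W_\phi .
\end{equation}
For normalized unramified data at $v\notin S$, the local integral on the right is
\[
\frac{L(s+\frac12,\As\Pi_v\otimes\chi_v)}{L(2s+2,\eta_v)\,L(4s+2,\eta_v^2)} .
\]
At the finite places we take measures which give rational volumes to compact open subgroups, and volume one to the integral points outside $S$. At the archimedean places we take the measures of Sections 3 and 4. Then $\mathrm{vol}(U(F)\backslash U(\A))\in\E^\times$, since up to $\Q(\ii)^\times$ it is a determinant with entries in the $\tau(E)$.

Let $v\in S$ be finite. By the Kirillov model, we can choose $W_v$ so that $a\mapsto W_v(\mathrm{diag}(a,1))$ is the characteristic function of a compact open subgroup of $E_v^\times$ whose intersection with $F_v^\times$ lies in $\ker\chi_v$. Let $C\subset\tilde H(F_v)$ be a small compact open subgroup fixing $W_v$. The orbit of $L$ under $\tilde H$ is open, with stabilizer $\{\mathrm{diag}(a,1)\}\cdot ZU$. So there is a vector $f_v$ which is supported on $\tilde P(F_v)C$ and equals $1$ on $C$. The local integral $Z_v(f_v,W_v)$ is then a positive rational number, independent of $s$, and its integrand has compact support modulo $Z(F_v)U(F_v)$.

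Let $f$ and $W$ be the products of these vectors with the normalized unramified ones, and put $Z_S:=\prod_{v\in S,\,v\nmid\infty}Z_v$. The character \eqref{similitude} takes the value $\chi(a)|a|$ on $\mathrm{diag}(a,1)$. Hence a change of variables gives
\[
Z_S({}^\sigma f,{}^\sigma W)={}^\sigma\chi(t_\sigma)\,\sigma(Z_S(f,W)).
\]
Together with \eqref{Gauss}, this shows that for all $\sigma\in\Aut(\C)$,
\begin{equation}\label{Z-S}
\sigma\left(\mathcal G(\chi)\,Z_S(f,W)\right)=\mathcal G({}^\sigma\chi)\,Z_S({}^\sigma f,{}^\sigma W)\neq0 .
\end{equation}

\subsection{The global modular symbol}
Let $\lambda_\infty$ be the product over $\iota\in\Phi$ of the functionals $\lambda$ of Section 4. Define
\[
\wp(f,W):=\int_{Z(\A)\tilde H(F)\backslash\tilde H(\A)}
\lambda_\infty\left(\mathcal E(\tilde\kappa_\infty\otimes f)\wedge\tilde\phi_W\right).
\]
Here the cochain has degree $6d+3d=\dim X_H^d$, and we regard it as a function by dividing by the volume form.

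We evaluate $\wp(f,W)$ in two ways. On one hand, apply \eqref{unfold} to the coordinates, and continue to $s=0$. The archimedean factors are the modular symbols \eqref{Z-infty}. By Proposition \ref{prop-nonvanishing}, we get
\[
\wp(f,W)=c_\infty\cdot\pi^{d(3-\ell)}\cdot Z_S(f,W)\cdot\frac{L^S(\frac12,\As\Pi\otimes\chi)}{L^S(2,\eta)\,L^S(2,\eta^2)},
\]
where $c_\infty\in\E^\times$ depends only on the infinity types and the measures. Since the local factors are nonzero, this shows in particular that the L-function is holomorphic at $\frac12$. The identity can be rewritten as
\begin{equation}\label{main-identity}
\frac{\wp(f,W)}{p(\Pi)}=c_\infty\cdot\mathcal G(\chi)\,Z_S(f,W)\cdot\mathcal L(\Pi,\chi).
\end{equation}

On the other hand, $\tilde H(F_\infty)=Z(F_\infty)\SL_2(E_\infty)$, because $F$ is totally imaginary. So the domain of integration, taken modulo the maximal compact subgroup at infinity and a small compact open subgroup, is a finite union of arithmetic quotients of $X_H^d$. Each of them is finitely covered by $\Gamma\backslash X_H^d$, for a small congruence subgroup $\Gamma\subset\SL_2(E)$. Hence
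\begin{equation}\label{topological}
\wp(f,W)=\sum_ir_i\int_{\Gamma\backslash X_H^d}\lambda_\infty\left(\Eis\big((g_if)|_{G(\A_\f)}\big)\wedge\phi_{g_iW}\right)
\end{equation}
with finitely many $r_i\in\Q$ and $g_i\in\tilde H(\A_\f)$. The same $r_i$, $g_i$ and $\Gamma$ serve for all the conjugates $({}^\sigma f,{}^\sigma W)$. The first form has moderate growth and the second is rapidly decreasing. By \cite[\S5]{Bo}, each integral in \eqref{topological} is the Poincar\'e pairing of a cohomology class with a compactly supported one. Such pairings commute with $\Aut(\C)$.

Let $\sigma\in\Aut(\C/\E)$. It does not change the infinity types, and it fixes $\lambda_\infty$ and $c_\infty$. By Proposition \ref{prop-Eis}, \eqref{period} and \eqref{topological},
\[
\sigma\left(\frac{\wp(f,W)}{p(\Pi)}\right)=\frac{\wp({}^\sigma f,{}^\sigma W)}{p({}^\sigma\Pi)} .
\]
Now (i) follows from \eqref{main-identity} and \eqref{Z-S}.

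For a general $\sigma\in\Aut(\C)$, the conjugates of the Eisenstein classes, of the cuspidal classes and of $\lambda_\infty$ agree with the objects attached to $({}^\sigma\Pi,{}^\sigma\chi)$ up to three nonzero scalars, which are independent of $i$. For $\lambda_\infty$ this follows from Lemma \ref{lemma-lambda}. Hence $\wp(f,W)$ vanishes if and only if $\wp({}^\sigma f,{}^\sigma W)$ does. By \eqref{main-identity} and \eqref{Z-S}, this is (ii). The proof of Theorem A is complete.

\section{Proofs of the corollaries}

We write $x\sim y$ if $x/y\in\Qb^\times$.

\begin{lemma}\label{lemma-period}
Up to $\sim$, the period $p(\Pi)$ is independent of $\Phi$, and $p(\Pi^\vee)\sim p(\Pi)$.
\end{lemma}

\begin{proof}
Replacing an embedding by its conjugate replaces $\vartheta_k$ by a proportional form, and exchanges the indices $p$ and $k-p$ in Lemma \ref{lemma-torus}. By that lemma, the ratio of the two forms is algebraic. The representation $\Pi^\vee$ is the twist of $\Pi$ by an algebraic Hecke character. Such a twist multiplies the restriction of $\phi_W$ to each connected component by an algebraic number.
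\end{proof}

\begin{proof}[Proof of Corollary B]
Let $\xi$ be an algebraic Hecke character of $F$ with $\xi_\iota\geq1$ and $\xi_{\bar\iota}\leq0$ for all $\iota\in\Phi$. By the main theorem of Kings and Sprang \cite{KS},
\[
L^S(0,\xi)\in\Qb\cdot\prod_{\iota\in\Phi}\Omega_\iota^{\xi_\iota-\xi_{\bar\iota}}\,\pi^{\xi_{\bar\iota}} .
\]
Applying this to $\eta|\cdot|^2$ and $\eta^2|\cdot|^2$, we get
\[
L^S(2,\eta)\,L^S(2,\eta^2)\in\Qb\cdot\prod_{\iota\in\Phi}\Omega_\iota^{3(\eta_\iota-\eta_{\bar\iota})}\,\pi^{3\eta_{\bar\iota}+4}.
\]

Suppose that $\ell\geq0$. The Euler factors of $\As\Pi\otimes\chi$ at the finite places of $S$ have no pole at $\frac12$, by \cite[Lemma 3.1]{Ch1} and the bound $\frac19$ of \cite{KSh} towards the Ramanujan conjecture. Their values are algebraic, as the local parameters are defined over $\Qb$. So the assertion follows from Theorem A.

Suppose that $\ell<0$. The pair $(\Pi^\vee,\chi^{-1})$ is compatible, and its invariants are $\eta^{-1}$, $\bar\Phi$ and $-\ell$. The period attached to $(\bar\iota,\bar\Phi)$ is $\sim\Omega_\iota$ by \cite[\S32]{Sh2}. Hence the previous case and Lemma \ref{lemma-period} give
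\[
L_\f(\tfrac12,\As\Pi^\vee\otimes\chi^{-1})\in\Qb\cdot p(\Pi)\cdot\prod_{\iota\in\Phi}\Omega_\iota^{3(\eta_\iota-\eta_{\bar\iota})}\,\pi^{-3\eta_\iota-\ell+1}.
\]
Apply the functional equation \cite[Theorem 1.4]{Ch1}. Its $\varepsilon$-factor at $\frac12$ is algebraic \cite{De1}. By \eqref{xy}, the quotient of the gamma factors at each archimedean place is a rational multiple of $\pi^{\sum_\epsilon(x_\epsilon+y_\epsilon)}=\pi^{8\ell}$. Since
\[
-3\eta_\iota-\ell+1+8\ell=3\eta_{\bar\iota}+\ell+1,
\]
the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $\Pi_j$ be the cuspidal representation attached to $A_j$, which has highest weight zero. Take $E=F^3$ and $\Pi=\Pi_1\otimes\Pi_2\otimes\Pi_3$. Let $\chi$ be the unitary character attached to $\varphi$. It is algebraic, and $(\eta_\iota,\eta_{\bar\iota})=(2,-2)$ for one of the two embeddings $\iota$. So $\Pi$ and $\chi$ are compatible, with $\ell=0$. By Corollary B, the L-value in question lies in $\Qb\cdot\pi^{-5}\Omega^{12}p(\Pi)$. By the K\"unneth formula, $p(\Pi)\sim p(\Pi_1)p(\Pi_2)p(\Pi_3)$.

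The characters $\xi_j$ exist by \cite{Ro2}. Hecke's integral for $L(A_j,\xi_j,1)$ is a $\Qb$-linear combination of the integrals of a form $\phi_W$, with $W$ algebraic, over finitely many geodesics joining cusps. Its archimedean factor lies in $\Q(\ii)^\times$ by Lemma \ref{lemma-torus}. Therefore $p_j\sim p(\Pi_j)$ for every admissible choice of $\xi_j$.

Finally, let $A_j$ come from a curve $A$ over $\Q$, and let $\epsilon_F$ be the odd quadratic character attached to $F$. By \cite{Ro1}, there is a Dirichlet character $\xi$ with $L(A,\xi,1)L(A,\xi\epsilon_F,1)\neq0$. Take $\xi_j=\xi\circ\mathrm N_{F/\Q}$, so that $p_j$ is this product. By \cite{Sh1} and the modular parametrization of $A$, it is an algebraic multiple of the product of the real and imaginary periods of $A$.
\end{proof}

\end{document}
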